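\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\e}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Noncommutative limit formulas for norms of tensor powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponential growth rate of the tensor powers of a bilinear form on two spaces of matrices. For the usual norm and for the completely bounded norm, the rate is the infimum of a family of $2$-dominated norms obtained by complex interpolation between rows and columns. The same method expresses the regularized R\'enyi divergence and relative entropy of two quantum channels through an interpolation norm that involves only one copy of each channel.
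\end{abstract}
\maketitle

\section{Introduction}

Let $u$ be a bilinear form on $E\times F$, where $E\subset M_n$ and $F\subset M_m$ are spaces of complex matrices. We write $\|u^{\otimes k}\|$ and $\|u^{\otimes k}\|_{\cb}$ for the norm and the jointly completely bounded norm of $u^{\otimes k}$, when $E^{\otimes k}$ and $F^{\otimes k}$ are again viewed as spaces of matrices. Equivalently, the $k$th power of the associated operator $E\to F^*$ acts from the minimal to the projective operator space tensor product. We prove the identities
\begin{equation}\label{eq:main}
\lim_{k\to\infty}\|u^{\otimes k}\|^{1/k}=\inf_{\theta,\eta\in[0,1]}\gamma^*_{\theta,\eta}(u),\qquad
\lim_{k\to\infty}\|u^{\otimes k}\|_{\cb}^{1/k}=\inf_{\theta\in[0,1]}\gamma^*_{\theta,1-\theta}(u).
\end{equation}
The quantities $\gamma^*_{\theta,\eta}$, defined in Section~\ref{sec:summing}, depend on a single copy of $u$. For spaces of diagonal matrices they all equal the $2$-dominated norm $\gamma_2^*$, and \eqref{eq:main} gives back, in the finite-dimensional complex case, the formula of Aubrun and M\"uller-Hermes \cite{AMH} for injective and projective tensor powers.

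On full matrix algebras the answer is explicit, and it extends to Schatten norms. For every linear map $\Phi:M_n\to M_m$ and $1\leq q\leq 2\leq p\leq\infty$ we obtain
\begin{equation}\label{eq:holder}
\lim_{k\to\infty}\|\Phi^{\otimes k}\|_{p\to q}^{1/k}=\inf\ \|a\|_{s_1}\|b\|_{s_2}\,\|\Psi\|_{2\to2}\,\|c\|_{t_1}\|d\|_{t_2},
\end{equation}
where the infimum runs over factorizations $\Phi(x)=c\,\Psi(axb)\,d$ and over exponents in $[2,\infty]$ with $\frac1{s_1}+\frac1{s_2}=\frac12-\frac1p$ and $\frac1{t_1}+\frac1{t_2}=\frac1q-\frac12$. Thus H\"older's inequality accounts for the entire growth rate.

Our second main result concerns two quantum channels $\cN,\cM$ with Choi matrices $J_\cN,J_\cM$. Let $\|\cdot\|_{[\theta]}$ be the complex interpolation norm between
\begin{equation}\label{eq:twonorms}
\|Z\|_{[0]}=\|\tr_{\mathrm{out}}(ZZ^*)\|_\infty^{1/2}\quad\text{and}\quad \|Z\|_{[1]}=\min\{\lambda\geq0: ZZ^*\leq\lambda^2J_\cM\}.
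\end{equation}
We show that the sandwiched R\'enyi divergence of order $\alpha>1$ satisfies
\begin{equation}\label{eq:renyi}
\lim_{k\to\infty}\frac1k D_\alpha(\cN^{\otimes k}\|\cM^{\otimes k})=\frac2\theta\log\big\|J_\cN^{1/2}\big\|_{[\theta]},\qquad \theta=1-\frac1\alpha,
\end{equation}
and that the regularized relative entropy is the limit of the right-hand side as $\theta\to0$. These regularized divergences determine the Stein exponent and the strong converse exponent of channel discrimination \cite{FFRS,FF}. The relative entropy of channels is not additive \cite{FFRS}, and we know of no earlier single-letter formula for these limits. Fawzi and Fawzi \cite{FF} approximate the limit in \eqref{eq:renyi} by convex programs on a growing number of copies.

Grothendieck-type theorems \cite{Pisier12,PS} describe the norms in \eqref{eq:main} for each fixed $k$, through decompositions into row and column parts. Such decompositions do not tensorize, so these theorems leave the growth rate undetermined. The new step is Theorem~\ref{thm:hull}: asymptotically, decomposing a tensor power into pieces which are small in different operator norms is the same as putting an analytic disc through a single copy.

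Several ingredients come from earlier work. The use of random tensors follows \cite{AMH}. Polynomial hulls were related to interpolation by S\l odkowski \cite{Slod}, and outer functions were used to interpolate factorization norms by Kouba \cite{Kouba} and Pisier \cite{PisierOH}. Beigi \cite{Beigi} treated the divergence of two states by interpolation. The closest precursor of Theorem~\ref{thm:hull} known to us is the characterization of weighted geometric means of two matrices in \cite{FMVW}, which we extend in Section~\ref{sec:means}. We do not answer the question on entanglement annihilation for matrix cones that lies behind \cite{AMH}; see Section~\ref{sec:open}.

\section{Preliminaries on interpolation and factorization}

All vector spaces are complex and finite-dimensional. We write $\|\cdot\|_p$ for the Schatten norms, and we give the unit circle $\T$ its uniform probability measure. The notation $\lesssim$ hides a factor bounded by a polynomial in $k$, whose degree and coefficients may depend on the fixed data.

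\subsection{Complex interpolation}

Consider two norms $\|\cdot\|_{[0]}$ and $\|\cdot\|_{[1]}$ on a space $V$. For $0<\theta<1$, the norm $\|x\|_{[\theta]}$ is the infimum of $\max_{j=0,1}\sup_t\|f(j+it)\|_{[j]}$ over bounded continuous functions $f:\{0\leq\re z\leq1\}\to V$ which are holomorphic in the open strip and satisfy $f(\theta)=x$.

We use the following standard facts (see \cite[Chapter 4]{BL} and \cite{Pisier98}). Interpolation commutes with duality. The function $\theta\mapsto\log\|x\|_{[\theta]}$ is convex on $[0,1]$, by reiteration. Multiplying $\|\cdot\|_{[1]}$ by $t>0$ multiplies $\|\cdot\|_{[\theta]}$ by $t^\theta$. The Schatten norms form an interpolation scale. The next lemma goes back to \cite{CCRSW}.

\begin{lem}\label{lem:twonorm}
Let $I\subset\T$ have measure $\theta$ and let $f\in H^\infty(V)$. If $\|f\|_{[1]}\leq C$ almost everywhere on $I$ and $\|f\|_{[0]}\leq C$ almost everywhere off $I$, then $\|f(0)\|_{[\theta]}\leq C$.
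\end{lem}

\begin{proof}
We may assume $0<\theta<1$. Let $\chi$ be the holomorphic function on the disc with $\chi(0)=\theta$ whose real part is the Poisson integral of $\mathbf 1_I$. Take $\ell\in V^*$ of norm less than $1$ in the dual of $\|\cdot\|_{[\theta]}$. By duality, $\ell=g(\theta)$ for a function $g$ on the strip whose values on the line $\re z=j$ have norm at most $1$ in the dual of $\|\cdot\|_{[j]}$. The function $\langle g\circ\chi,f\rangle$ lies in $H^\infty$ and is bounded by $C$ on $\T$. Hence $|\ell(f(0))|\leq C$.
\end{proof}

\subsection{Analytic discs and outer functions}

A \emph{disc} in $V$ is a $V$-valued function holomorphic near the closed unit disc. We need three classical theorems.
\begin{enumerate}
\item[(P)] If $\psi:V\to[-\infty,\infty)$ is upper semicontinuous, then the function $x\mapsto\inf\{\int_\T\psi\circ f: f\text{ a disc},\ f(0)=x\}$ is plurisubharmonic or identically $-\infty$ (Poletsky \cite{Pol}).
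\item[(H)] Let $K\subset V$ be compact. If $|P(x)|\leq\sup_K|P|$ for all polynomials $P$, then $h(x)\leq\sup_Kh$ for all plurisubharmonic functions $h$ on $V$ (see \cite[Theorem 4.3.4]{Hor}).
\item[(W)] A step function $A$ from $\T$ to the positive definite matrices equals $G^*G$ almost everywhere, for some $G$ with $G,G^{-1}\in H^\infty$ (Wiener and Masani \cite{WM}). Transposing, one also has a factorization of the form $A=GG^*$.
\end{enumerate}

\subsection{Row and column 2-summing norms}\label{sec:summing}

Fix $p\in[2,\infty]$ and define $r$ by $\frac1r=\frac12-\frac1p$. For a linear map $v$ from $E\subset M_n$ to a Hilbert space, set
\begin{align*}
\pi_{2,0}(v)&=\inf\{\|b\|_r: \|v(x)\|\leq\|xb\|_2\text{ for all }x\in E\},\\
\pi_{2,1}(v)&=\inf\{\|a\|_r: \|v(x)\|\leq\|ax\|_2\text{ for all }x\in E\}.
\end{align*}
These are norms, since $\|xb\|_2^2$ is linear in $bb^*$ and $\|b\|_r^2=\|bb^*\|_{r/2}$ with $r/2\geq1$. Let $\pi_{2,\theta}$ be the norms interpolating between them. If $p=\infty$ and $E$ is diagonal, all of them equal the $2$-summing norm, by the Pietsch factorization theorem.

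Now give $E$ an exponent $p_1\geq2$ and $F$ an exponent $p_2\geq2$, with associated exponents $r_1,r_2$. For a bilinear form $u$ on $E\times F$, let
\[
\gamma^*_{\theta,\eta}(u)=\inf\big\{\pi_{2,\theta}(v)\,\pi_{2,\eta}(w): |u(x,y)|\leq\|v(x)\|\,\|w(y)\|\text{ for all }x,y\big\}.
\]
The constraint means that $u(x,y)=T(v(x),w(y))$ for a bilinear form $T$ of norm at most $1$. We denote by $\|u^{\otimes k}\|_{p_1,p_2}$ the norm of $u^{\otimes k}$ with respect to the Schatten norms on $E^{\otimes k}$ and $F^{\otimes k}$. In \eqref{eq:main}, and whenever $\|\cdot\|_\cb$ appears, we take $p_1=p_2=\infty$.

\subsection{Grothendieck-type inequalities}

The noncommutative Khintchine inequality (see \cite{Pisier98}) states that for $x_i\in M_N$, independent random signs $\e_i$ and $2\leq p\leq\infty$,
\begin{equation}\label{eq:khintchine}
\E\Big\|\sum\e_ix_i\Big\|_p^2\leq C\Big(\Big\|\sum x_i^*x_i\Big\|_{p/2}+\Big\|\sum x_ix_i^*\Big\|_{p/2}\Big),
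\end{equation}
where $C=O(p)$ for finite $p$, and hence $C=O(\log 2N)$ for $p=\infty$.

Spaces of matrices are exact with constant $1$, so the theorem of Pisier and Shlyakhtenko \cite{PS} (see also \cite[Section 18]{Pisier12}) applies to them. It provides an absolute constant $C_0$ such that every bilinear form $U$ on two spaces of matrices is a sum $U_0+U_1$ with
\begin{equation}\label{eq:osgt}
\begin{aligned}
|U_0(x,y)|^2&\leq C_0\|U\|_\cb^2\,\tr(f_0x^*x)\tr(g_1yy^*),\\
|U_1(x,y)|^2&\leq C_0\|U\|_\cb^2\,\tr(f_1xx^*)\tr(g_0y^*y),
\end{aligned}
\end{equation}
for some states $f_0,f_1,g_0,g_1$. Conversely, a form with $|U(x,y)|\leq\|xb\|_2\|ay\|_2$ or $|U(x,y)|\leq\|ax\|_2\|yb\|_2$ has $\|U\|_\cb\leq\|a\|_2\|b\|_2$.

We also use two elementary splitting rules.
\begin{enumerate}
\item[(S1)] If $ZZ^*\leq\sum_jB_j$ with $B_j\geq0$, then $Z=\sum_jX_j$ with $X_jX_j^*\leq B_j$. Indeed, $Z$ is the row $(B_j^{1/2})_j$ times a contraction.
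\item[(S2)] If $|U(x,y)|^2\leq\sum_iA_i(x)\sum_jB_j(y)$ for squared Hilbertian norms $A_i,B_j$, then $U=\sum_{i,j}U_{ij}$ with $|U_{ij}(x,y)|^2\leq A_i(x)B_j(y)$. Indeed, $U$ extends from the diagonals to a contractive form on the two Hilbertian direct sums, and we take its blocks.
\end{enumerate}

\section{Regularization of sums of operator norms}

Let $V$ have dimension $d$. We call \emph{chart} a linear bijection $L$ from $V$ onto a space $M_{a,b}$ of rectangular matrices. It defines a norm $\|X\|_L=\|L^{\otimes k}X\|_\infty$ on each $V^{\otimes k}$, and $\|x^{\otimes k}\|_L=\|x\|_L^k$. Given a compact set $\cL$ of charts, possibly of different shapes, define for $X\in V^{\otimes k}$
\[
\|X\|_\cL=\inf\Big\{\sum_j\|X_j\|_{L_j}: X=\sum_jX_j,\ L_j\in\cL\Big\}.
\]

\begin{thm}\label{thm:hull}
For every $x\in V$ we have
\[
\lim_{k\to\infty}\|x^{\otimes k}\|_\cL^{1/k}=\inf_f\ \max_{\zeta\in\T}\ \min_{L\in\cL}\|f(\zeta)\|_L,
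\]
where the infimum is over discs $f$ in $V$ with $f(0)=x$.
\end{thm}

\begin{proof}
The function $\varphi(y)=\min_{L\in\cL}\|y\|_L$ is continuous. For a disc with $f(0)=x$, the mean value property gives $x^{\otimes k}=\int_\T f^{\otimes k}$. Hence $\|x^{\otimes k}\|_\cL\leq(\max_\T\varphi\circ f)^k$, which is one inequality.

For the other one, assume $x\neq0$ and let $\beta=\liminf\|x^{\otimes k}\|_\cL^{1/k}$. The set $K=\{\varphi\leq1\}$ is compact and invariant under multiplication by $\T$. A homogeneous polynomial $P$ of degree $k$ can be written as $P(y)=\ell(y^{\otimes k})$ with a permutation-invariant linear form $\ell$. Since $K$ contains the unit ball of each $\|\cdot\|_L$, Lemma~\ref{lem:schurweyl} gives
\[
|\ell(X)|\leq(k+1)^{d^2}\|X\|_L\sup_K|P|\qquad(X\in V^{\otimes k},\ L\in\cL).
\]
Summing over a decomposition of $x^{\otimes k}$, we get
\begin{equation}\label{eq:polybound}
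|P(x)|\leq(k+1)^{d^2}\|x^{\otimes k}\|_\cL\sup_K|P|.
\end{equation}

Now let $P$ be homogeneous of degree $m\geq1$, and let $\lambda$ be a linear form with $\lambda(x)=1$. For $k=jm+i$ with $0\leq i<m$, apply \eqref{eq:polybound} to $P^j\lambda^i$. Taking $k$th roots along a subsequence which realizes $\beta$ shows that $|P(x)|\leq\beta^m\sup_K|P|$.

Fix $c>\beta$ and put $y=x/c$. Each homogeneous component of an arbitrary polynomial $P$ is bounded on $K$ by $\sup_K|P|$, so $|P(y)|\leq(1-\beta/c)^{-1}\sup_K|P|$. Applying this to the powers of $P$ removes the constant. Thus $y$ lies in the polynomial hull of $K$.

Let $h$ be the function associated with $\psi=\log\varphi$ in (P). Constant discs show that $h\leq0$ on $K$, so $h(y)\leq0$ by (H). Given $\e>0$, there is therefore a disc $f$ with $f(0)=y$ and $\int_\T\log\varphi\circ f<\e$. For small $\delta>0$, the continuous function $\log(\varphi\circ f+\delta)$ also has integral less than $\e$. Approximating it uniformly, we find a polynomial $g$ with $\re g\geq\log\varphi\circ f$ on $\T$ and $\re g(0)<\e$. The disc $\tilde f=c\,e^{g(0)-g}f$ satisfies $\tilde f(0)=x$ and $\varphi\circ\tilde f\leq ce^\e$ on $\T$. Letting $\e\to0$ and $c\to\beta$ ends the proof.
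\end{proof}

If $c$ is larger than the limit, then by compactness of $\T$ there are a disc $f$ with $f(0)=x$ and a step function $\zeta\mapsto L_\zeta\in\cL$ such that $\|f(\zeta)\|_{L_\zeta}<c$ on $\T$. We use the theorem in this form.

\section{Proof of the main identities for spaces of matrices}

\subsection{The upper bounds}

We begin with the behaviour of $\gamma^*_{\theta,\eta}$ under tensor powers.

\begin{prop}\label{prop:upper}
For all $k\geq 1$ and $\theta,\eta\in[0,1]$, we have
\[
\|u^{\otimes k}\|_{p_1,p_2}\leq\gamma^*_{\theta,\eta}(u)^k\qquad\text{and}\qquad\|u^{\otimes k}\|_\cb\leq\gamma^*_{\theta,1-\theta}(u)^k.
\]
\end{prop}

\begin{proof}
Inequalities between Hilbertian seminorms are stable under tensor products. So if $\|v(x)\|\leq\|xb\|_2$ on $E$, then
\[
\|v^{\otimes k}(x)\|\leq\|xb^{\otimes k}\|_2\leq\|b\|_{r_1}^k\|x\|_{p_1}\qquad(x\in E^{\otimes k}),
\]
and similarly for left multipliers. This gives $\|v^{\otimes k}\|\leq\pi_{2,\theta}(v)^k$ for $\theta\in\{0,1\}$. The three lines theorem, applied to $z\mapsto f(z)^{\otimes k}$ for functions $f$ on the strip with $f(\theta)=v$, extends this to all $\theta$. If $u=T(v\,\cdot\,,w\,\cdot\,)$ with $\|T\|\leq1$, then $\|T^{\otimes k}\|\leq1$ and the first inequality follows.

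For the second one, suppose that $\pi_{2,\theta}(v)<1$ and $\pi_{2,1-\theta}(w)<1$, and let $v_z,w_z$ be functions on the strip which witness this. Put $u_z=T(v_z\,\cdot\,,w_{1-z}\,\cdot\,)$, so that $u_\theta=u$. When $\re z=0$, we have
\[
|u_z^{\otimes k}(x,y)|\leq\|xb^{\otimes k}\|_2\,\|a^{\otim k}y\|_2
\]
for some $a,b$ with $\|a\|_2,\|b\|_2\leq1$. When $\re z=1$, left and right are exchanged. On both lines $\|u_z^{\otimes k}\|_\cb\leq1$, so the same holds at $z=\theta$. For $\theta\in\{0,1\}$ the boundary estimate applies directly.
\end{proof}

\subsection{The reverse inequalities}

Fix $\e\in(0,1)$. For $t\in[1,\infty]$, consider the compact set of positive definite matrices
\[
\cR_t(n)=\{\rho\in M_n:\rho\geq\tfrac\e n 1,\ \|\rho\|_t\leq1+\e\}.
\]
Each $\rho\in\cR_{r_1/2}(n)$ gives a \emph{right form} $x\mapsto\tr(\rho x^*x)$ and a \emph{left form} $x\mapsto\tr(\rho xx^*)$ on $E$. Right and left forms on $F$ come from $\cR_{r_2/2}(m)$ in the same way.

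Let $V$ be the space of bilinear forms on $E\times F$. A form $A$ on $E$ and a form $B$ on $F$, viewed as positive operators with respect to fixed bases, define the chart $u\mapsto u(A^{-1/2}\,\cdot\,,B^{-1/2}\,\cdot\,)$. The resulting norm on $V^{\otimes k}$ is the norm of a bilinear form with respect to $A^{\otimes k}$ and $B^{\otimes k}$. Let $\cL$ be the set of all these charts. Let $\cL_\cb$ be the subset in which one form is left and the other is right.

\begin{prop}\label{prop:decomp}
We have $\|u^{\otimes k}\|_\cL\lesssim\|u^{\otimes k}\|_{p_1,p_2}$ and $\|u^{\otimes k}\|_{\cL_\cb}\lesssim\|u^{\otimes k}\|_\cb$.
\end{prop}

\begin{proof}
Write $U=u^{\otimes k}$. Let $\Omega$ be the compact convex set of quadruples $\omega=(f_0,f_1,g_0,g_1)$ of positive matrices, with $f_j\in M_n^{\otimes k}$, $g_j\in M_m^{\otimes k}$, $\|f_j\|_{r_1/2}\leq1$ and $\|g_j\|_{r_2/2}\leq1$. Put
\[
A_\omega(x)=\tr(f_0x^*x)+\tr(f_1xx^*),\qquad B_\omega(y)=\tr(g_0y^*y)+\tr(g_1yy^*).
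\]
Take finite families $x_i\in E^{\otimes k}$ and $y_i\in F^{\otimes k}$, and rotate the $y_i$ so that $U(x_i,y_i)\geq0$. The exponents $p_j/2$ and $r_j/2$ are conjugate, so \eqref{eq:khintchine} yields
\[
\sum_i|U(x_i,y_i)|=\E\,U\Big(\sum\e_ix_i,\sum\e_iy_i\Big)\leq\kappa\max_{\omega\in\Omega}\sum_i\big(A_\omega(x_i)+B_\omega(y_i)\big),
\]
with $\kappa\lesssim\|U\|_{p_1,p_2}$. The functions
\[
\omega\mapsto\sum_i\big(\kappa A_\omega(x_i)+\kappa B_\omega(y_i)-|U(x_i,y_i)|\big)
\]
form a convex cone of affine functions on $\Omega$, each with a nonnegative maximum. By the minimax theorem, one $\omega$ satisfies $|U(x,y)|\leq\kappa(A_\omega(x)+B_\omega(y))$ for all $x,y$.

Since $U$ is invariant under simultaneous permutations of the $k$ factors, we may average and assume that $f_j,g_j$ are permutation-invariant. Rescaling $x$ and $y$ gives $|U(x,y)|^2\leq4\kappa^2A_\omega(x)B_\omega(y)$. By Lemma~\ref{lem:definetti}, up to a polynomial factor, $A_\omega$ and $B_\omega$ are dominated by sums of polynomially many tensor powers of left and right forms. Rule (S2) now gives the first estimate.

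For the second one, average the decomposition \eqref{eq:osgt} over permutations. By the Cauchy--Schwarz inequality, the averaged forms satisfy \eqref{eq:osgt} with the averaged states. Apply Lemma~\ref{lem:definetti} and (S2) to $U_0$ and $U_1$ separately. Only pairs of opposite types occur.
\end{proof}

\begin{thm}\label{thm:main}
Let $E\subset M_n$ and $F\subset M_m$ be subspaces, and let $u$ be a bilinear form on $E\times F$. For $p_1,p_2\in[2,\infty]$ we have
\[
\lim_{k\to\infty}\|u^{\otimes k}\|_{p_1,p_2}^{1/k}=\inf_{\theta,\eta\in[0,1]}\gamma^*_{\theta,\eta}(u).
\]
For $p_1=p_2=\infty$ we also have $\lim_k\|u^{\otimes k}\|_\cb^{1/k}=\inf_{\theta\in[0,1]}\gamma^*_{\theta,1-\theta}(u)$.
\end{thm}

\begin{proof}
Let $c>\liminf\|u^{\otimes k}\|_{p_1,p_2}^{1/k}$. By Proposition~\ref{prop:decomp} and Theorem~\ref{thm:hull}, there are a disc $\zeta\mapsto u_\zeta$ with $u_0=u$ and step functions $A_\zeta,B_\zeta$, whose values are left or right forms, such that
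\[
|u_\zeta(x,y)|^2\leq c^2A_\zeta(x)B_\zeta(y)\qquad(\zeta\in\T).
\]
Let $I$ and $I'$ be the sets where the chosen forms $A_\zeta$ and $B_\zeta$ are left forms, and let $\theta$ and $\eta$ be their measures.

By (W) there are families $v_\zeta:E\to\C^{\dim E}$ and $w_\zeta:F\to\C^{\dim F}$, invertible in $H^\infty$, with $\|v_\zeta x\|^2=A_\zeta(x)$ and $\|w_\zeta y\|^2=B_\zeta(y)$ almost everywhere on $\T$. The bilinear forms $u_\zeta(v_\zeta^{-1}\,\cdot\,,w_\zeta^{-1}\,\cdot\,)$ define an $H^\infty$ function of norm at most $c$ on $\T$. By the maximum principle,
\[
|u(x,y)|\leq c\,\|v_0x\|\,\|w_0y\|.
\]
On $I$ we have $\pi_{2,1}(v_\zeta)\leq\sqrt{1+\e}$, and off $I$ we have $\pi_{2,0}(v_\zeta)\leq\sqrt{1+\e}$. Lemma~\ref{lem:twonorm} gives $\pi_{2,\theta}(v_0)\leq\sqrt{1+\e}$, and likewise $\pi_{2,\eta}(w_0)\leq\sqrt{1+\e}$. Hence $\gamma^*_{\theta,\eta}(u)\leq(1+\e)c$. Since $\e$ and $c$ are arbitrary, Proposition~\ref{prop:upper} completes the proof of the first identity.

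For the completely bounded norm, repeat the argument with $\cL_\cb$. Then $I'$ is the complement of $I$, so that $\eta=1-\theta$.
\end{proof}

\subsection{Full matrix algebras}

When $E$ and $F$ are full matrix algebras, the interpolation can be carried out explicitly. We read $r/0$ as $\infty$.

\begin{thm}\label{thm:full}
If $E=M_n$ and $F=M_m$, both identities of Theorem~\ref{thm:main} remain true when $\gamma^*_{\theta,\eta}(u)$ is replaced by
\[
\inf\ \|a\|_{r_1/\theta}\,\|b\|_{r_1/(1-\theta)}\,\|a'\|_{r_2/\eta}\,\|b'\|_{r_2/(1-\eta)},
\]
the infimum being over matrices such that $|u(x,y)|\leq\|axb\|_2\,\|a'yb'\|_2$ for all $x,y$.
\end{thm}

\begin{proof}
The map $v(x)=axb$ satisfies $\pi_{2,\theta}(v)\leq\|a\|_{r_1/\theta}\|b\|_{r_1/(1-\theta)}$. This is clear for $\theta\in\{0,1\}$. Otherwise, by polar decomposition and continuity we may take $a,b$ positive definite and of norm $1$ in these norms, and use the family $v_z(x)=a^{z/\theta}xb^{(1-z)/(1-\theta)}$. So the new quantity is at least $\gamma^*_{\theta,\eta}(u)$.

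Conversely, return to the previous proof and let $\rho_\zeta$ be the matrix defining $A_\zeta$. By (W) there are $a_\zeta,b_\zeta$, invertible in $H^\infty$, such that $(a_\zeta^*a_\zeta,b_\zeta b_\zeta^*)$ equals $(\rho_\zeta,1)$ on $I$ and $(1,\rho_\zeta)$ off $I$. We can take $v_\zeta(x)=a_\zeta xb_\zeta$. Lemma~\ref{lem:twonorm}, applied to the Schatten norms of exponents $\infty$ and $r_1$, bounds both $\|a_0\|_{r_1/\theta}$ and $\|b_0\|_{r_1/(1-\theta)}$ by $\sqrt{1+\e}$. The same applies to $w_\zeta$, and we conclude as before.
\end{proof}

Formula \eqref{eq:holder} is the case $u(x,y)=\tr(\Phi(x)y)$, with $p_1=p$ and $p_2$ conjugate to $q$. Indeed, the constraint in Theorem~\ref{thm:full} says that $\Phi(x)=b'\,\Psi(axb)\,a'$ for some $\Psi$ with $\|\Psi\|_{2\to2}\leq1$.

\section{Extension to divergences of quantum channels}

For states $\rho,\sigma$, and for $\alpha>1$ and $\theta=1-1/\alpha$, the sandwiched R\'enyi divergence is
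\[
D_\alpha(\rho\|\sigma)=\tfrac1\theta\log\|\sigma^{-\theta/2}\rho\,\sigma^{-\theta/2}\|_\alpha,
\]
and $D_1(\rho\|\sigma)=\tr\rho(\log\rho-\log\sigma)$. Here functions of $\sigma$ are taken on its range, which is required to contain that of $\rho$. These quantities are nondecreasing in $\alpha$ and do not increase under measurements (see \cite{Beigi}).

Let $\cN,\cM:M_a\to M_b$ be quantum channels. Their Choi matrices $J\in M_a\otimes M_b$ satisfy $\tr_{\mathrm{out}}J=1$, where $\tr_{\mathrm{out}}$ is the partial trace over $M_b$. For a state $\tau\in M_a$, put $J^\tau=(\tau^{1/2}\otimes1)J(\tau^{1/2}\otimes1)$. The divergence of the channels is
\[
D_\alpha(\cN\|\cM)=\sup_\tau D_\alpha(J_\cN^\tau\|J_\cM^\tau).
\]
It is superadditive, so $\frac1kD_\alpha(\cN^{\otimes k}\|\cM^{\otimes k})$ converges to its supremum, which we call $D^\infty_\alpha$. We assume that the range of $J_\cN$ lies in that of $J_\cM$, since otherwise $D_\alpha^\infty=\infty$.

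The norms \eqref{eq:twonorms} are considered on the space $V$ of matrices $Z\in M_{ab}$ whose range lies in that of $J_\cM$. We use the same notation on $V^{\otimes k}$, with $J_\cM^{\otimes k}$ in place of $J_\cM$. Finally, set $Z_\cN=J_\cN^{1/2}$ and $\phi(\theta)=\log\|Z_\cN\|_{[\theta]}$.

\begin{thm}\label{thm:channels}
For $\alpha>1$ and $\theta=1-1/\alpha$ we have $D_\alpha^\infty=2\phi(\theta)/\theta$. Moreover, $D_1^\infty=2\phi'(0^+)$.
\end{thm}

We first turn a bound on tests into a decomposition. Call $(P,Q)$ a \emph{$k$-test} if $P=\tr\big(T(J_\cN^{\otimes k})^\tau\big)$ and $Q=\tr\big(T(J_\cM^{\otimes k})^\tau\big)$ for some state $\tau\in M_a^{\otimes k}$ and some $0\leq T\leq1$.

\begin{lem}\label{lem:tests}
Let $\lambda,h>0$. If $P-\lambda Q\leq h$ for all $k$-tests, then $Z_\cN^{\otimes k}=X+Y$ with $X,Y\in V^{\otimes k}$, $\|X\|_{[0]}\leq\sqrt h$ and $\|Y\|_{[1]}\leq\sqrt\lambda$.
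\end{lem}

\begin{proof}
Let $\Delta=J_\cN^{\otimes k}-\lambda J_\cM^{\otimes k}$. The largest value of $P-\lambda Q$ is the maximum of $\tr(W\Delta)$ over states $\tau$ and matrices $0\leq W\leq\tau\otimes1$. By semidefinite duality, it equals the minimum of $\|\tr_{\mathrm{out}}S\|_\infty$ over $S\geq0$ with $S\geq\Delta$. Apply (S1) to $J_\cN^{\otimes k}\leq S+\lambda J_\cM^{\otimes k}$. The part $Y$ lies in $V^{\otimes k}$, and hence so does $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:channels} for $\alpha>1$]
Let $f$ be a $V$-valued function on the strip with $f(\theta)=Z_\cN$ and boundary norms at most $C$. Fix $k$ and $\tau$, and put $\rho=(J_\cN^{\otimes k})^\tau$, $\sigma=(J_\cM^{\otimes k})^\tau$ and
\[
G(z)=\sigma^{-z/2}(\tau^{1/2}\otimes1)f(z)^{\otimes k}.
\]
Then $\|G(z)\|_2\leq C^k$ for $\re z=0$ and $\|G(z)\|_\infty\leq C^k$ for $\re z=1$. So $\|G(\theta)\|_{2\alpha}\leq C^k$. Since $G(\theta)G(\theta)^*=\sigma^{-\theta/2}\rho\,\sigma^{-\theta/2}$, we obtain $D_\alpha^\infty\leq2\phi(\theta)/\theta$.

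For the reverse inequality, write $D=D_\alpha^\infty$. By monotonicity under measurements, every $k$-test with $P>\lambda Q$ satisfies
\[
P\leq\lambda^{1-\alpha}P^\alpha Q^{1-\alpha}\leq\lambda^{1-\alpha}e^{(\alpha-1)kD}=:h.
\]
Given $t>0$, choose $\lambda=(t^{-2}e^{(\alpha-1)D})^{k/\alpha}$, so that $h=t^{2k}\lambda=(t^2e^D)^{k\theta}$. Lemma~\ref{lem:tests} gives a decomposition $Z_\cN^{\otimes k}=X+Y$ with
\begin{equation}\label{eq:Kfunctional}
\|X\|_{[0]}+t^k\|Y\|_{[1]}\leq2\,(te^{D/2})^{k\theta}.
\end{equation}

Suppose first that $J_\cM$ is invertible, so that $V=M_{ab}$. Let $L_0$ rearrange $Z$ into the $a\times ab^2$ matrix whose rows are indexed by the input basis. Then $(L_0Z)(L_0Z)^*=\tr_{\mathrm{out}}(ZZ^*)$. Let $L_1Z=tJ_\cM^{-1/2}Z$. On $V^{\otimes k}$, these two charts induce the norms $\|\cdot\|_{[0]}$ and $t^k\|\cdot\|_{[1]}$. By \eqref{eq:Kfunctional}, Theorem~\ref{thm:hull} and Lemma~\ref{lem:twonorm},
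\[
\inf_{\eta\in[0,1]}\big(\phi(\eta)+\eta\log t\big)\leq\theta\log t+\theta D/2.
\]
Choose $t$ such that $-\log t$ is a subgradient of the convex function $\phi$ at $\theta$. The infimum is then attained at $\eta=\theta$, which gives $\phi(\theta)\leq\theta D/2$.

If $J_\cM$ is singular, replace it by $J_\cM+\delta1$ in the definition of $\|\cdot\|_{[1]}$ and work on all of $M_{ab}$. The bound \eqref{eq:Kfunctional} still holds, so the previous paragraph applies to the modified norms. Fix $C>e^{\theta D/2}$, and map the strip conformally to the disc, sending $\theta$ to $0$. The line $\re z=1$ becomes an arc $I$ of measure $\theta$. For each $\delta>0$ we obtain $f_\delta\in H^\infty$ with $f_\delta(0)=Z_\cN$, such that $\|f_\delta\|_{[0]}\leq C$ off $I$ and $f_\delta f_\delta^*\leq C^2(J_\cM+\delta1)$ on $I$.

These constraints are convex and weak-$*$ closed, so a weak-$*$ limit point $f$ as $\delta\to0$ satisfies them with $\delta=0$. It takes values in $V$ on $I$, hence everywhere. Lemma~\ref{lem:twonorm} gives $\|Z_\cN\|_{[\theta]}\leq C$, as required.
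\end{proof}

The case $\alpha=1$ now amounts to the continuity of $D_\alpha^\infty$ at $1$, a question raised in \cite{FF}. We believe that proofs of this continuity have been announced recently, and we claim no priority for it. The interpolation formula gives a short argument.

\begin{proof}[Proof of Theorem~\ref{thm:channels} for $\alpha=1$]
Since $\phi$ is convex and $\phi(0)=0$, the ratio $2\phi(\theta)/\theta$ decreases to $R_+=2\phi'(0^+)$ as $\theta\to0$. By the first part, $R_+\geq D_1^\infty\geq0$. Suppose that $D_1^\infty<R<R_+$.

Every $k$-test satisfies $P\log(1/Q)\leq kD_1^\infty+\log2$. Hence there is $c\in(0,1)$ such that, for large $k$, all $k$-tests with $P>e^{kR}Q$ have $P\leq c^2$. Lemma~\ref{lem:tests} gives $Z_\cN^{\otimes k}=X+Y$ with $\|X\|_{[0]}\leq c$ and $\|Y\|_{[1]}\leq e^{kR/2}$. In particular $\|Y\|_{[0]}\leq2$, so $\|Y\|_{[\theta]}\leq2e^{k\theta R/2}$ for $0<\theta<1$.

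The first part of the theorem, applied to $\cN^{\otimes k}$ and $\cM^{\otimes k}$, shows that $\|Z_\cN^{\otimes k}\|_{[\theta]}=e^{k\phi(\theta)}$. Since $\phi(\theta)\geq\theta R/2$, it follows that $\|X\|_{[\theta]}\leq3e^{k\phi(\theta)}$. Fix $\eta\in(0,1)$ with $c'=c^{1-\eta}3^\eta<1$. By log-convexity,
\[
e^{k\phi(\eta\theta)}\leq\|X\|_{[\eta\theta]}+\|Y\|_{[\eta\theta]}\leq c'e^{k\eta\phi(\theta)}+2e^{k\eta\theta R/2}.
\]
Take $\theta=2s/(k\eta)$ with $s>0$ fixed, and let $k\to\infty$. We get $e^{sR_+}\leq c'e^{sR_+}+2e^{sR}$, which is false for large $s$.
\end{proof}

\section{Discussion}

\subsection{An example and quantum games}

Interior values of $\theta$ are really needed. Let $\Phi:M_{n+1}\to M_{n+1}$ keep the entries $(0,j)$ and $(j,0)$ for $1\leq j\leq n$ and erase the others. Then $\Phi^{\otimes k}$ keeps one block of size $n^{|S|}\times n^{k-|S|}$ for each $S\subset\{1,\dots,k\}$, and these blocks use disjoint rows and columns. Hence
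\[
\|\Phi^{\otimes k}\|_{\infty\to2}^2=\sum_{j=0}^k\binom kj n^{\min(j,k-j)},\qquad\lim_{k\to\infty}\|\Phi^{\otimes k}\|_{\infty\to2}^{1/k}=\sqrt2\,n^{1/4}.
\]
In \eqref{eq:holder}, this value is attained with $s_1=s_2=4$ and $a=b=\operatorname{diag}(n^{1/8},n^{-1/8},\dots,n^{-1/8})$. By contrast, the norm of a single copy is $\sqrt2$, and the endpoints $\theta\in\{0,1\}$ only give the bound $\sqrt{n+1}$.

A quantum XOR game \cite{RV} is described by a form $u(x,y)=\tr(M(x\otimes y))$. Its unentangled and entangled biases agree with $\|u\|$ and $\|u\|_\cb$ up to absolute constants, and the parity of $k$ copies is described by $u^{\otimes k}$. For a rank-one quantum game, the entangled value is $\|u\|_\cb^2$, and it fails to be multiplicative under parallel repetition \cite{CJPP}. Theorem~\ref{thm:full} gives the exact exponential rate in each of these cases.

\subsection{Geometric means of several matrices}\label{sec:means}

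Motivated by composite hypothesis testing, Frenkel, Mosonyi, Vrana and Weiner \cite{FMVW} studied the matrices whose tensor powers are dominated by mixtures of the tensor powers of a given family. They showed that weighted geometric means are the optimal ones for commuting families and for families of two matrices. For a general family, their role is played by values of analytic functions.

\begin{cor}
Let $\mathcal A\subset M_N$ be a compact set of positive definite matrices, and let $Q\geq0$. The following are equivalent.
\begin{enumerate}
\item There are probability measures $\mu_k$ on $\mathcal A$ with $Q^{\otimes k}\leq e^{o(k)}\int A^{\otimes k}\,\mathrm d\mu_k(A)$.
\item For every $c>1$ there is $G\in H^\infty(M_N)$ with $GG^*\in\mathcal A$ almost everywhere on $\T$ and $Q\leq c\,G(0)G(0)^*$.
\item There is a probability measure $\mu$ on $\mathcal A$ with $Q^{\otimes k}\leq\int A^{\otimes k}\,\mathrm d\mu(A)$ for all $k$.
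\end{enumerate}
\end{cor}

\begin{proof}
Assume (1). By Carath\'eodory's theorem in the space of permutation-invariant matrices, we may take $\mu_k$ supported on polynomially many points. Let $\cL$ consist of the charts $Z\mapsto A^{-1/2}Z$ with $A\in\mathcal A$. By (S1), $\|(Q^{1/2})^{\otimes k}\|_\cL\leq e^{o(k)}$. Theorem~\ref{thm:hull} gives a disc $f$ with $f(0)=Q^{1/2}$ and a step function $A_\zeta\in\mathcal A$ with $ff^*\leq cA_\zeta$ on $\T$. Write $A_\zeta=GG^*$ as in (W). The maximum principle for $G^{-1}f$ yields (2).

If (2) holds, then $G(0)^{\otimes k}=\int_\T G^{\otimes k}$, so $Q^{\otimes k}\leq c^k\int_\T(GG^*)^{\otimes k}$ by the Cauchy--Schwarz inequality. A weak limit point of the distributions of $GG^*$ as $c\to1$ satisfies (3). Clearly (3) implies (1).
\end{proof}

\subsection{The remaining exponents}\label{sec:open}

Our argument needs $p\geq2\geq q$ in \eqref{eq:holder} because it relies on \eqref{eq:khintchine}. A unital map $\Phi$ is positive exactly when $\|\Phi\|_{\infty\to\infty}=1$. The case $p=q=\infty$ therefore contains the question of which unital maps have only positive tensor powers, and in particular whether they must be completely positive or completely copositive \cite{MRW}. This question and the related one on entanglement annihilation \cite{AMH23} are not settled here. To our knowledge both remain open for matrix algebras, even after the recent construction of bound entangled states with a negative partial transpose \cite{Faisal}.

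\appendix

\section{The symmetrization argument}

The first lemma shows that a permutation-invariant linear form is almost normed by tensor powers.

\begin{lem}\label{lem:schurweyl}
Let $\ell$ be a permutation-invariant linear form on $M_{a,b}^{\otimes k}$, and let $N=\max(a,b)$. For every $X\in M_{a,b}^{\otimes k}$,
\[
|\ell(X)|\leq(k+1)^{N^2/2}\,\|X\|_\infty\sup_{\|Z\|_\infty\leq1}|\ell(Z^{\otimes k})|.
\]
\end{lem}

\begin{proof}
Composing $\ell$ with a compression, we may assume $a=b=N$. Then $\ell(X)=\tr(MX)$, where $M$ commutes with the permutations of the factors of $(\C^N)^{\otimes k}$. By Schur--Weyl duality,
\[
U^{\otimes k}=\bigoplus_\lambda\pi_\lambda(U)\otimes1_{m_\lambda},\qquad M=\bigoplus_\lambda M_\lambda\otimes1_{m_\lambda},
\]
where the $\pi_\lambda$ are inequivalent irreducible representations of the unitary group, of dimensions $d_\lambda$. The sum $\sum d_\lambda^2$ is the dimension of the $k$th symmetric power of $M_N$, so it is at most $(k+1)^{N^2}$. The orthogonality relations give
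\[
\int|\ell(U^{\otimes k})|^2\,\mathrm dU=\sum_\lambda m_\lambda^2\|M_\lambda\|_2^2/d_\lambda.
\]
By the Cauchy--Schwarz inequality,
\[
\|M\|_1\leq\sum_\lambda m_\lambda\sqrt{d_\lambda}\,\|M_\lambda\|_2\leq\Big(\sum_\lambda d_\lambda^2\Big)^{1/2}\Big(\int|\ell(U^{\otimes k})|^2\,\mathrm dU\Big)^{1/2}.\qedhere
\]
\end{proof}

The second lemma is a Schatten norm version of the post-selection inequality of Christandl, K\"onig and Renner \cite{CKR}. Let $D=(k+1)^{n^2}$, and let $\omega=\int\sigma^{\otimes k}\,\mathrm d\sigma$, where $\mathrm d\sigma$ is the Hilbert--Schmidt probability measure on the states of $M_n$. Their inequality says that every permutation-invariant state on $M_n^{\otimes k}$ is at most $D\omega$.

\begin{lem}\label{lem:definetti}
Let $t\in[1,\infty]$, and let $f\in M_n^{\otimes k}$ be positive and permutation-invariant with $\|f\|_t\leq1$. Then $f\leq D\sum_{j=0}^D\rho_j^{\otimes k}$ for some $\rho_0,\dots,\rho_D\in\cR_t(n)$.
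\end{lem}

\begin{proof}
For $t=\infty$, take $\rho_j=1$. Otherwise $f^t\leq D\omega$, so $f\leq(D\omega)^{1/t}$ by operator monotonicity. The matrix $\omega$ is invertible and commutes with all $U^{\otimes k}$, hence with all $\sigma^{\otimes k}$. Since also $\sigma^{\otimes k}\leq D\omega$, we get
\[
(D\omega)^{1/t}=D\int(D\omega)^{1/t-1}\sigma^{\otimes k}\,\mathrm d\sigma\leq D\int(\sigma^{1/t})^{\otimes k}\,\mathrm d\sigma\leq D\int\big(\sigma^{1/t}+\tfrac\e n1\big)^{\otimes k}\,\mathrm d\sigma.
\]
The matrices $\sigma^{1/t}+\frac\e n1$ belong to $\cR_t(n)$. Permutation-invariant Hermitian matrices form a real space of dimension at most $D$, so Carath\'eodory's theorem replaces the last integral by a convex combination of $D+1$ terms.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMH23} G.~Aubrun and A.~M\"uller-Hermes, \emph{Annihilating entanglement between cones}, arXiv:2110.11825.

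\bibitem{AMH} G.~Aubrun and A.~M\"uller-Hermes, \emph{Limit formulas for norms of tensor power operators}, arXiv preprint, October 2024.

\bibitem{Beigi} S.~Beigi, \emph{Sandwiched R\'enyi divergence satisfies data processing inequality}, J. Math. Phys. 54 (2013).

\bibitem{BL} J.~Bergh and J.~L\"ofstr\"om, \emph{Interpolation spaces}, Springer, 1976.

\bibitem{CKR} M.~Christandl, R.~K\"onig and R.~Renner, \emph{Postselection technique for quantum channels with applications to quantum cryptography}, Phys. Rev. Lett. 102 (2009).

\bibitem{CCRSW} R.~Coifman, M.~Cwikel, R.~Rochberg, Y.~Sagher and G.~Weiss, \emph{A theory of complex interpolation for families of Banach spaces}, Adv. Math. 43 (1982).

\bibitem{CJPP} T.~Cooney, M.~Junge, C.~Palazuelos and D.~P\'erez-Garc\'ia, \emph{Rank-one quantum games}, Comput. Complexity 24 (2015).

\bibitem{Faisal} I.~Faisal, \emph{Bound entanglement with negative partial transpose exists in every local dimension at least three}, arXiv:2611.34921.

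\bibitem{FFRS} K.~Fang, O.~Fawzi, R.~Renner and D.~Sutter, \emph{Chain rule for the quantum relative entropy}, Phys. Rev. Lett. 124 (2020).

\bibitem{FF} H.~Fawzi and O.~Fawzi, \emph{Defining quantum divergences via convex optimization}, Quantum 5 (2021).

\bibitem{FMVW} P.~E.~Frenkel, M.~Mosonyi, P.~Vrana and M.~Weiner, \emph{Error bounds for composite quantum hypothesis testing and a new characterization of the weighted Kubo--Ando geometric means}, arXiv preprint, 2025.

\bibitem{Hor} L.~H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{Kouba} O.~Kouba, \emph{On the interpolation of injective or projective tensor products of Banach spaces}, J. Funct. Anal. 96 (1991).

\bibitem{MRW} A.~M\"uller-Hermes, D.~Reeb and M.~M.~Wolf, \emph{Positivity of linear maps under tensor powers}, J. Math. Phys. 57 (2016).

\bibitem{PisierOH} G.~Pisier, \emph{The operator Hilbert space $OH$, complex interpolation and tensor norms}, Mem. Amer. Math. Soc. 122 (1996).

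\bibitem{Pisier98} G.~Pisier, \emph{Non-commutative vector valued $L_p$-spaces and completely $p$-summing maps}, Ast\'erisque 247 (1998).

\bibitem{Pisier12} G.~Pisier, \emph{Grothendieck's theorem, past and present}, Bull. Amer. Math. Soc. 49 (2012).

\bibitem{PS} G.~Pisier and D.~Shlyakhtenko, \emph{Grothendieck's theorem for operator spaces}, Invent. Math. 150 (2002).

\bibitem{Pol} E.~A.~Poletsky, \emph{Plurisubharmonic functions as solutions of variational problems}, Proc. Sympos. Pure Math. 52, Part 1 (1991).

\bibitem{RV} O.~Regev and T.~Vidick, \emph{Quantum XOR games}, ACM Trans. Comput. Theory 7 (2015).

\bibitem{Slod} Z.~S\l odkowski, \emph{Polynomial hulls with convex sections and interpolating spaces}, Proc. Amer. Math. Soc. 96 (1986).

\bibitem{WM} N.~Wiener and P.~Masani, \emph{The prediction theory of multivariate stochastic processes, I}, Acta Math. 98 (1957).

\end{thebibliography}

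\end{document}
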